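\documentclass[a4paper,12pt]{amsart}
\usepackage{hyperref,amsmath,amsthm,amsfonts,amssymb,mathrsfs}

\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\conj}{conj}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\E}{\mathscr{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Monopoles and locally minimising closed geodesics on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
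\maketitle
\thispagestyle{empty}

\section*{Abstract}
\begin{quote}
{\footnotesize
We find a \emph{monopole inequality} for the lengths of geodesic loops on a hyperk\"ahler four-manifold. It implies that no Ricci-flat K3 surface has a locally length-minimising closed geodesic, which disproves a conjecture of Gao and Douglas. In every dimension, we show that any closed curve on a compact simply-connected hyperk\"ahler manifold can be contracted with an arbitrarily small increase of length. Hence the injectivity radius of such a manifold equals its conjugate radius.}
\end{quote}

\section*{Introduction}

A closed geodesic is \emph{locally minimising} if no nearby closed curve is shorter. On a flat torus every closed geodesic has this property. Arguing from the winding states of nonlinear sigma models, P.~Gao and M.R.~Douglas \cite{GaoDou} conjectured that a nonflat compact Calabi--Yau manifold of real dimension $D$, such as a K3 surface or a quintic threefold, also has locally minimising closed geodesics, and that the number of those of length less than $L$ grows like $L^D$.

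For K3 surfaces, the study of such geodesics goes back to J.-P.~Bourguignon and S.-T.~Yau \cite{BouYau} (see also \cite{Bou}). They proved that the curvature vanishes along any closed geodesic whose second variation is nonnegative, so that a minimum would have to be degenerate. J.O.~Lye \cite{Lye} showed that geodesics with nonnegative second variation do occur on very symmetric Kummer surfaces; thus the second variation cannot decide the question. Closed geodesics on collapsing K3 surfaces, and their indices, are studied in \cite{Oli}.

In this paper we show that the conjecture fails for \emph{every} Ricci-flat K3 surface. Our approach has an analogue in the work of R.~Pantilie and J.C.~Wood \cite{PanWoo} on twistorial harmonic morphisms with one-dimensional fibres (cf.\ \cite{Cal}). There, the inverse square of the length of the fundamental vertical field satisfies a monopole equation, even when the fibres are not the orbits of isometries. Here we consider, in place of the fibres, the geodesic loops based at the points of the manifold. The inverse square of their length satisfies an inequality, to which the maximum principle applies.

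In Section \ref{section:facts}, we collect the facts that we need on curvature and on the second variation. In Section \ref{section:four}, we obtain the monopole inequality (Theorem \ref{thm:monopole}) and deduce that a hyperk\"ahler four-manifold with a locally minimising closed geodesic is flat (Theorem \ref{thm:main4}).

In Section \ref{section:higher}, we extend the inequality to all dimensions. There it shows that a locally minimising closed geodesic is never isolated: it is a fibre of a flat, totally geodesic cylinder $S^1\times\R^3$ (Theorem \ref{thm:cylinder}). These cylinders are studied in Section \ref{section:cylinders}. The outcome, in Section \ref{section:loops}, is that on a compact simply-connected hyperk\"ahler manifold all sublevel sets of the energy of closed curves are connected (Theorem \ref{thm:connected}). In particular, the estimate $\inj\geq\pi/\sqrt{K_{\max}}$, which W.~Klingenberg \cite{Kli} proved for simply-connected even-dimensional manifolds of positive curvature, holds for these Ricci-flat manifolds (Corollary \ref{cor:inj}).

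In Section \ref{section:deep}, we consider any compact Ricci-flat manifold with finite fundamental group, and show that it has essentially only finitely many minima of length protected by a barrier of given height (Theorem \ref{thm:deep}). This applies to the quintic. We do not decide whether the quintic has locally minimising closed geodesics, nor do we count those with arbitrarily low barriers. Finally, in Section \ref{section:example}, we construct locally minimising closed geodesics on some irreducible hyperk\"ahler eight-manifolds; so Theorem \ref{thm:main4} is special to dimension four.

\section{Some facts on hyperk\"ahler manifolds and closed geodesics} \label{section:facts}

In this section we fix our notation; see \cite{Bes} and \cite{Kli-book} for background. Manifolds are assumed to be connected.

\begin{defn}
A \emph{hyperk\"ahler manifold} is a Riemannian manifold $M$ with parallel orthogonal complex structures $I_1,I_2,I_3$ such that $I_1I_2=I_3$. We write $I_0$ for the identity, and call $I=\sum_{a=1}^3s_aI_a$, with $|s|=1$, a \emph{compatible} complex structure. The \emph{quaternionic line} $\Hq v$ of a nonzero vector $v$ is the span of $I_0v,\dots,I_3v$.
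\end{defn}

We put $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $R_vX=R(X,v)v$. Any compatible $I$ commutes with $R(X,Y)$, and therefore $R(IX,IY)=R(X,Y)$. The following lemma is standard.

\begin{lem} \label{lem:curv}
For any nonzero tangent vector $v$ and compatible $I$, we have
\begin{equation} \label{e:curv}
R_{Iv}=IR_vI^{-1},\qquad IR(v,Iv)=R_v+R_{Iv},\qquad \sum_{a=0}^3R_{I_av}=0\,.
\end{equation}
Moreover, the following assertions are equivalent:

{\rm (i)} $R_v=0$;

{\rm (ii)} $R(X,Y)=0$ for all $X,Y\in\Hq v$;

{\rm (iii)} the curvature four-tensor vanishes whenever two of its arguments lie in $\Hq v$.
\end{lem}
\begin{proof}
The first identity is immediate. The second is obtained by applying $I$ to $R(v,Iv)X+R(Iv,X)v+R(X,v)Iv=0$. Take $I=I_1$ in it, and add the same identity for $I_2v$. Since $R(I_2v,I_3v)=-R(v,I_1v)$, this gives the third. Note that, consequently,
\begin{equation} \label{e:curv2}
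R(v,Iv)=-IR_v-R_vI\,,\qquad 2R_v=\sum_{a=1}^3I_aR(v,I_av)\,.
\end{equation}

As $R(I_av,I_bv)=R(v,I_a^{-1}I_bv)$, the first of these shows that (i) implies (ii). If (ii) holds, the second gives $R_w=0$ for all $w\in\Hq v$. Thus $R(X,w)w'$ is skew in $w,w'\in\Hq v$. By (ii) and the Bianchi identity it is also symmetric, and (iii) follows. Clearly, (iii) implies (i).
\end{proof}

By \eqref{e:curv}, $M$ is Ricci-flat. Hence the metric, and with it each $I_a$, is real-analytic in harmonic coordinates \cite{DeTKaz}.

Curves will be parametrised by $[0,1]$, and closed curves by $S^1=\R/\Z$. We denote the length by $L$ and the energy by $E(c)=\int_0^1|\dot c|^2\,\dif t$. Along a (possibly broken) geodesic $c$, the \emph{index form} is
$$Q(Y,Z)=\int_0^1\bigl(\langle Y',Z'\rangle-\langle R_{\dot c}Y,Z\rangle\bigr)\dif t\,,$$
where $Y'=\nabla_tY$. If $Y$ is continuous and piecewise smooth, the second derivative at $\sigma=0$ of the energy of $t\mapsto\exp_{c(t)}(\sigma Y(t))$ is $2Q(Y,Y)$. On a hyperk\"ahler manifold, \eqref{e:curv} gives
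\begin{equation} \label{e:trace}
\sum_{a=0}^3Q(I_aY,I_aY)=4\int_0^1|Y'|^2\,\dif t\,.
\end{equation}

\begin{defn} \label{defn:min}
A nonconstant closed geodesic $c$ is \emph{locally minimising} if $L(\gamma)\geq L(c)$ for every piecewise smooth closed curve $\gamma$ whose velocity is sufficiently close to $\dot c$, uniformly in $TM$. It is \emph{stable} if $Q(Y,Y)\geq0$ for all periodic vector fields $Y$ along $c$.
\end{defn}

\begin{rem} \label{rem:min}
1) By rounding corners, it is equivalent to ask that $c$ be a local minimum of length among smooth closed curves in the $C^1$ topology. This is weaker than minimality in the $C^0$ topology.

2) As $E\geq L^2$, a locally minimising closed geodesic also minimises the energy among the same curves. In particular, it is stable.

3) Let $\Lambda M$ be the space of closed curves of class $H^1$. A nonconstant local minimum point of $E$ on $\Lambda M$ is locally minimising, as is seen by reparametrising $\gamma$ with constant speed.
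\end{rem}

\begin{prop}[cf.\ \cite{BouYau}] \label{prop:BY}
Let $c$ be a stable closed geodesic on a hyperk\"ahler manifold $M$. Then $R_{\dot c}$ vanishes on $\Hq\dot c$; equivalently, the parallel fields $I_a\dot c$ are Jacobi fields. If $\dim M=4$, then $R=0$ along $c$.
\end{prop}
\begin{proof}
By \eqref{e:trace}, the four nonnegative numbers $Q(I_a\dot c,I_a\dot c)$ have sum zero. So each $I_a\dot c$ is in the kernel of $Q$. The last assertion follows from Lemma \ref{lem:curv}.
\end{proof}

\section{The monopole inequality on hyperk\"ahler four-manifolds} \label{section:four}

We start with the model for what follows.

\begin{exm}[\cite{GibHaw}, \cite{JonTod}, \cite{PanWoo}] \label{exm:GH}
A submersive harmonic morphism $\varphi:(M^4,g)\to(N^3,h)$ has the local form
$$g=\lambda^{-2}\varphi^*(h)+\lambda^2\theta^2,$$
where $\lambda$ is the length of the fundamental vertical field. By \cite[\S5]{PanWoo}, it is twistorial if and only if the \emph{monopole equation}
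$$(\dif^{\mathscr H}-\alpha)(\lambda^{-2})=*_{\mathscr H}\,\dif\theta$$
holds on the horizontal distribution $\mathscr H$, for some basic one-form $\alpha$.

Suppose that $h$ is flat, $\alpha=0$ and $\lambda$ is constant along the fibres. Then $g$ is a hyperk\"ahler metric of Gibbons and Hawking, and $\lambda^{-2}$ is harmonic on $N^3$, hence on $M^4$. If the fibres are circles, their length is a constant multiple of $\lambda$. So, by the maximum principle, no fibre is locally shortest unless $\lambda$ is constant and $g$ is flat.
\end{exm}

Now let $M^4$ be any hyperk\"ahler four-manifold, not necessarily complete. Let $c$ be a nonconstant geodesic with $c(0)=c(1)=x$, such that no $c(t)$ with $0<t\leq1$ is conjugate to $c(0)$ along $c$. We call $c$ a \emph{geodesic loop without conjugate points}. By the implicit function theorem, applied to the equation $\exp_y(v)=y$, it belongs to a smooth family of such loops $c_y$, based at the points $y$ near $x$. We call
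$$V(y)=L(c_y)^{-2}$$
the \emph{potential} of the family.

\begin{thm} \label{thm:monopole}
On a hyperk\"ahler four-manifold, the potential of a family of geodesic loops without conjugate points is subharmonic:
$$\Delta V=\trace\Hess V\geq0\,.$$
Equality holds at $y$ if and only if the curvature tensor vanishes along $c_y$.
\end{thm}
\begin{proof}
We compute at $x$. Put $e(y)=E(c_y)=1/V(y)$, $v=\dot c(0)$ and $w=\dot c(1)-\dot c(0)$. The first variation formula gives $\grad e=2w$. Let $J_a$ be the Jacobi field along $c$ with $J_a(0)=J_a(1)=I_av$. Moving the base point along the geodesic with initial velocity $I_av$, we obtain $\Hess e(I_av,I_av)=2Q(J_a,J_a)$. The vectors $I_av$ form an orthogonal basis, and $|I_av|^2=e$. Hence
$$e\,\Delta e=2\sum_{a=0}^3Q(J_a,J_a)\,.$$

Let $\widetilde w$ be the parallel field along $c$ with $\widetilde w(1)=w$, and put $Y(t)=\dot c(t)-t\,\widetilde w(t)$. Then $Y(0)=Y(1)=v$, $|Y'|=|w|$ and $Y''=0$. The fields $Z_a=I_aY-J_a$ vanish at both ends, so $Q(J_a,Z_a)=0$. By \eqref{e:trace},
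$$e\,\Delta e=8|w|^2-2\sum_{a=0}^3Q(Z_a,Z_a)=2|\grad e|^2-2\sum_{a=0}^3Q(Z_a,Z_a)\,.$$
Equivalently,
\begin{equation} \label{e:monopole}
\Delta V=2V^3\sum_{a=0}^3Q(Z_a,Z_a)\,.
\end{equation}

As there are no conjugate points, $Q$ is positive definite on fields which vanish at both ends. So $\Delta V\geq0$, with equality if and only if each $I_aY$ is a Jacobi field, that is, $R_{\dot c}I_aY=0$. Now $Y$ vanishes at most once, and elsewhere the $I_aY$ span the tangent space. Thus equality holds if and only if $R_{\dot c}=0$ along $c$. By Lemma \ref{lem:curv}, this means that $R=0$ along $c$.
\end{proof}

We come to our first main result.

\begin{thm} \label{thm:main4}
A hyperk\"ahler four-manifold which has a locally minimising closed geodesic is flat.
\end{thm}
\begin{proof}
Let $c$ be such a geodesic and put $x=c(0)$. By Proposition \ref{prop:BY}, the curvature vanishes along $c$. So $c$ is a geodesic loop without conjugate points; let $V$ be the potential of the corresponding family.

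For $y$ near $x$, the loop $c_y$ is a piecewise smooth closed curve whose velocity is uniformly close to $\dot c$. Hence $V$ has a local maximum at $x$. By Theorem \ref{thm:monopole} and the strong maximum principle, $V$ is constant near $x$. Therefore $\Delta V=0$ near $x$ and, by Theorem \ref{thm:monopole} again, the curvature vanishes on a neighbourhood of $x$. By real-analyticity, it vanishes everywhere.
\end{proof}

K3 surfaces carry Ricci-flat K\"ahler metrics \cite{Yau}, and every Einstein metric on a K3 surface is hyperk\"ahler \cite{Hit}. Being compact and simply-connected, a K3 surface has no flat metric. We obtain the following.

\begin{cor} \label{cor:K3}
No Einstein metric on a K3 surface has a locally minimising closed geodesic. In particular, the conjecture of Gao and Douglas is false. \qed
\end{cor}

\section{Locally minimising closed geodesics in higher dimensions} \label{section:higher}

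In this section $M$ is a complete hyperk\"ahler manifold of any dimension. The fields $I_a\dot c$ no longer span the tangent space, and the monopole inequality becomes degenerate elliptic. We therefore use the following maximum principle (cf.\ its use for rigidity in \cite{BreSch}).

\begin{thm}[{J.-M.~Bony \cite[\S3]{Bon}}] \label{thm:Bony}
Let $X,X_0,\dots,X_r$ be smooth vector fields and let $u\geq0$ be a smooth function such that $\sum_aX_a(X_au)+Xu\leq0$. Then any integral curve of one of $X_0,\dots,X_r$ which meets $u^{-1}(0)$ is contained in it.
\end{thm}

\begin{defn} \label{defn:cylinder}
For a nonconstant closed geodesic $c$, define $\Phi_c:S^1\times\R^3\to M$ by
$$\Phi_c(t,s)=\exp_{c(t)}\Bigl(\sum_{a=1}^3s_aI_a\dot c(t)\Bigr),$$
and put $c_s=\Phi_c(\cdot\,,s)$. We say that $c$ \emph{generates a flat cylinder} if $\Phi=\Phi_c$ satisfies
\begin{equation} \label{e:cylinder}
\nabla_t\partial_t\Phi=0\,,\qquad\partial_a\Phi=I_a\partial_t\Phi\qquad(a=1,2,3)\,,
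\end{equation}
where $\partial_a=\partial/\partial s_a$.
\end{defn}

If \eqref{e:cylinder} holds, then $\nabla_a\partial_t\Phi=\nabla_t\partial_a\Phi=0$. Thus the four coordinate fields are parallel along $\Phi$, and they are orthogonal and of length $L(c)$. Hence $\Phi$ is a totally geodesic immersion, with flat induced metric, whose tangent spaces are quaternionic lines. Each $c_s$ is a closed geodesic of length $L(c)$, and $\Phi_{c_s}(t,s')=\Phi_c(t,s+s')$. Note that the projection of the cylinder onto $\R^3$ is as in Example \ref{exm:GH}, with $\lambda$ constant.

\begin{thm} \label{thm:cylinder}
On a complete hyperk\"ahler manifold, any locally minimising closed geodesic $c$ generates a flat cylinder, and $c_s$ is locally minimising for all small $s$.
\end{thm}
\begin{proof}
Choose $N$ so large that each arc $c\bigl([j/N,(j+1)/N]\bigr)$ lies in a strongly convex ball. Let $U$ be a small neighbourhood of $x^0=(c(j/N))_{j\in\Z/N\Z}$ in the Riemannian product $M^N$. For $x\in U$, let $\gamma_x$ be the closed broken geodesic with $\gamma_x(j/N)=x_j$, and put $e(x)=E(\gamma_x)$. Let $v_j$ be the outgoing velocity at $x_j$, and $v_j+w_j$ the incoming one. Then $\grad e=2(w_j)_j$. Define vector fields on $U$ by $X_a=(I_av_j)_j$, for $a=0,\dots,3$.

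Let $Y$ be the continuous field along $\gamma_x$ with $Y(j/N)=v_j$, and $Y''=0$ on each segment. On the segment which ends at $x_j$ we have $|Y'|=N|w_j|$. Since short segments minimise the energy, $\Hess e(X_a,X_a)\leq2Q(I_aY,I_aY)$. So, by \eqref{e:trace},
\begin{equation} \label{e:monopoleN}
\sum_{a=0}^3\Hess e(X_a,X_a)\leq8N\sum_j|w_j|^2=2N|\grad e|^2.
\end{equation}

If $U$ is small enough, then $u=e-e(x^0)\geq0$ on $U$, and $\gamma_x$ is a locally minimising closed geodesic for each $x\in u^{-1}(0)$. By \eqref{e:monopoleN}, Theorem \ref{thm:Bony} applies with $X=-\sum_a\nabla_{X_a}X_a-2N\grad e$. We may rotate the triple $(I_1,I_2,I_3)$. Hence, for any compatible $I$, the integral curve $x(\sigma)$ of the field $(Iv_j)_j$ through $x^0$ stays in $u^{-1}(0)$. It exists for $|\sigma|<\delta$, where $\delta>0$ does not depend on $I$.

Put $f(t,\sigma)=\gamma_{x(\sigma)}(t)$; this is a smooth family of stable closed geodesics. Both $\partial_\sigma f$ and, by Proposition \ref{prop:BY}, $I\partial_tf$ are Jacobi fields along them. They agree at the vertices, so they are equal. Therefore
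$$\nabla_\sigma\partial_tf=\nabla_t(I\partial_tf)=0\,,\qquad\nabla_\sigma\partial_\sigma f=I\nabla_\sigma\partial_tf=0\,,$$
and $f(t,\sigma)=\exp_{c(t)}(\sigma I\dot c(t))$. We have shown that, for $|s|<\delta$, the curve $c_s$ is a locally minimising closed geodesic, and that $\tau=\partial_t\Phi_c$ is parallel along the geodesic $r(\sigma)=\Phi_c(t,\sigma s)$, $0\leq\sigma\leq1$.

Let $s\neq0$. Then $\dot r=|s|I\tau$ for a compatible $I$. By Proposition \ref{prop:BY} and \eqref{e:curv}, $R_{\dot r}$ vanishes on $\Hq\tau$. So $\sigma I_a\tau$ is a Jacobi field along $r$. It has the same initial data as the Jacobi field $\sigma(\partial_a\Phi_c)(t,\sigma s)$, and so equals it. Thus \eqref{e:cylinder} holds for $|s|<\delta$, and hence everywhere, by real-analyticity.
\end{proof}

\begin{rem}
1) In particular, no locally minimising closed geodesic on a complete hyperk\"ahler manifold is geometrically isolated.

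2) A quaternion-linear map from a quaternionic line is zero or a homothety onto its image. So a flat cylinder in a Riemannian product of Ricci-flat K3 surfaces would make one of the factors flat. Hence Corollary \ref{cor:K3} holds also for these products.
\end{rem}

\section{Flat cylinders in compact hyperk\"ahler manifolds} \label{section:cylinders}

In this section $M$ is a compact hyperk\"ahler manifold. Let $c$ generate a flat cylinder, and let $F=\Phi_c^*R$ be the curvature of the bundle $\E=\Phi_c^*TM$. Using the index $0$ for the coordinate $t$, we have $F_{01}=-F_{23}$, $F_{02}=-F_{31}$ and $F_{03}=-F_{12}$. Thus $\E$ carries a periodic instanton, and
\begin{equation} \label{e:charge}
\trace(F\wedge F)=2\sum_{a=1}^3|F_{0a}|^2\;\dif t\wedge\dif s_1\wedge\dif s_2\wedge\dif s_3\,.
\end{equation}
Following \cite{GarMur}, we view this instanton as a monopole on $\R^3$ whose Higgs field is the operator $\nabla_t$. We shall see that stability forces a gap in the spectrum of the Higgs field, and that the gap forces the average of \eqref{e:charge} to vanish.

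\begin{prop} \label{prop:flatlimit}
Let $\CC$ be a nonempty compact set of stable closed geodesics on $M$. Suppose that each $c\in\CC$ generates a flat cylinder, with $c_s\in\CC$ for all $s\in\R^3$. Then $\Phi_c^*R=0$ for some $c\in\CC$.
\end{prop}
\begin{proof}
Let $k(c)$ be the dimension of the space of parallel periodic fields along $c$. This function is upper semicontinuous. Let $k$ be its maximum on $\CC$, and $\CC_0$ the compact set on which the maximum is attained. Fix $c\in\CC_0$.

We first show that $c_s\in\CC_0$ for all $s$. The set of such $s$ is closed, so it suffices to treat small $s$. The operator $-\nabla_t^2$ on periodic fields along $c_s$ is self-adjoint for the $L^2$ product $(\cdot\,,\cdot)$, and it commutes with $\nabla_t$ and with each $I_a$. For small $s$, its lowest $k$ eigenvalues are separated from the others. Their sum $\mu(s)\geq0$ is therefore smooth, with $\mu(0)=0$. The sum $W_s$ of the corresponding eigenspaces is preserved by $\nabla_t$ and the $I_a$.

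Write $v=\dot c_s$, and let $Y\in W_s$. By stability, $(R_vY,Y)\leq\|Y'\|^2\leq\mu\|Y\|^2$. Applying this to $I_1Y,I_2Y,I_3Y$ and using \eqref{e:curv}, we get $(R_vY,Y)\geq-3\mu\|Y\|^2$. By polarisation and \eqref{e:curv2},
$$\bigl|(R(v,I_av)Y,Z)\bigr|\leq6\mu\,\|Y\|\,\|Z\|\qquad(Y,Z\in W_s)\,.$$
If we identify fields by parallel transport in the direction $s_a$, then the derivative of $\nabla_t$ with respect to $s_a$ is $R(I_av,v)$. Hence, for an orthonormal basis $(Y_j)$ of $W_s$,
$$|\partial_a\mu|=2\,\Bigl|\sum_j\bigl(R(I_av,v)Y_j,Y_j'\bigr)\Bigr|\leq12k\,\mu^{3/2}.$$
As $\mu(0)=0$, it follows that $\mu=0$ near $0$, which is what we wanted.

Let $P_t$ denote parallel transport along $c_s$ from $0$ to $t\in\R$, so that $P_1$ is the holonomy. On the compact set $\CC_0$, the eigenvalue $1$ of the holonomy has constant multiplicity. So the other eigenvalues avoid a fixed arc about $1$. On the complexification of $\E|_{t=0}$ we can therefore define $\Theta=\log P_1$ by holomorphic functional calculus, taking $\log1=0$ and values in ${\rm i}\,(0,2\pi)$ on the rest of the spectrum. The covariant derivatives of $P_t$ with respect to $s$ are given by iterated integrals of $R$ and its derivatives. Thus, for $0\leq t\leq1$, they are bounded on $\R^3$, and so are $\Theta$ and its derivatives.

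The maps $P_t\,e^{-t\Theta}$ have period $1$ in $t$. They identify the complexification of $\E$ with the pull-back to $S^1\times\R^3$ of its restriction to $t=0$. Let $\nabla^0$ be the pulled-back connection. Its curvature $F^0$ does not involve $\dif t$, so $F^0\wedge F^0=0$. Also, $\nabla-\nabla^0$ and its covariant derivative are bounded. By the Chern--Weil transgression formula, $\trace(F\wedge F)$ is the differential of a bounded three-form. From \eqref{e:charge} and Stokes' theorem,
$$\int_{S^1\times B(0,r)}|F|^2\leq Cr^2\qquad(r>0)\,.$$

Balls in $\R^3$ have volume of order $r^3$. So, by averaging, for each integer $j\geq1$ there is an $s^j\in\R^3$ such that the integral of $|F|^2$ over $S^1\times B(s^j,j)$ is less than $1/j$. A subsequence of $(c_{s^j})$ converges to some $c^\infty\in\CC$. The corresponding cylinders converge smoothly on compact sets, and so $\Phi_{c^\infty}^*R=0$.
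\end{proof}

\begin{prop} \label{prop:rigid}
Suppose that $M$ is compact and simply-connected. If a closed geodesic $c$ generates a flat cylinder, then $\Phi_c^*R\neq0$.
\end{prop}
\begin{proof}
We begin with two identities which hold on any hyperk\"ahler manifold. Let $v$ be a unit vector and put $e_a=I_av$, for $a=0,\dots,3$. As the $I_a$ are parallel, pointwise linear identities for $R$ may be differentiated covariantly.

(A) \emph{For each $k\geq0$, the tensor $\sum_a\nabla^2_{e_a,e_a}\nabla^kR$ is a universal linear combination of terms of the following form: take $\nabla^iR\otimes\nabla^jR$ with $i+j=k$, contract once between the two factors, insert $e_a$ in two slots, sum over $a$, and permute the free slots.}

Indeed, \eqref{e:curv} gives $\sum_a(\nabla_YR)(Z,e_a)e_a=0$. By pair symmetry and the second Bianchi identity, $\sum_a(\nabla_{e_a}R)(e_a,X)=0$. The second Bianchi identity also gives
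$$(\nabla^2_{e_a,e_a}R)(X,Y)=-(\nabla^2_{e_a,X}R)(Y,e_a)-(\nabla^2_{e_a,Y}R)(e_a,X)\,.$$
On commuting the derivatives on the right and summing over $a$, only the terms coming from the Ricci identity remain. This proves (A) for $k=0$. For $k\geq1$, differentiate this case $k$ times, and move $e_a,e_a$ to the first two slots by Ricci identities.

(B) \emph{For any $w$, $(\nabla_XR)(w,Y)$ is a universal linear combination of the terms $(\nabla_{I_aw}R)(I_bX,I_dY)$, with $0\leq a,b,d\leq3$.}

Indeed, put $T(X,Y)=(\nabla_XR)(w,Y)$. By the second Bianchi identity,
\begin{align*}
(\nabla_wR)(X,Y)&=T(X,Y)-T(Y,X)\,,\\
(\nabla_{Iw}R)(X,IY)&=T(X,Y)+T(IY,IX)\,.
\end{align*}
So, modulo terms of the stated form, $T(I_aX,I_aY)\equiv-T(X,Y)$ for $a=1,2,3$. Since $I_3=I_1I_2$, we get $T\equiv-T$, which proves (B).

Now suppose that $\Phi_c^*R=0$. Lift $\Phi_c$ to a map $\Psi:\R^4\to M$, scaled so that the coordinate fields are unit vectors $e_a=I_ae_0$. The bundle $\Psi^*TM$ has a parallel orthonormal frame, in which the tensors $\nabla^kR$ become bounded functions on $\R^4$. As $\Psi$ is totally geodesic, the tensor in (A) is the Laplacian of $\nabla^kR$. Recall that a bounded function on $\R^4$ with constant Laplacian is constant. We claim that every $\nabla^kR$ is constant.

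By Lemma \ref{lem:curv}, $R$ vanishes along $\Psi$ whenever two of its arguments are among the $e_a$. Take $k=0$ in (A), and insert $e_b$ in a free slot. In each term, one of the two factors then has two such arguments. Hence $R(e_b,\cdot\,,\cdot\,,\cdot)$ is harmonic, and so constant. It follows that each term of (A), for $k=0$, is constant: either each factor contains one $e_a$, or the term vanishes. Therefore $R$ is constant.

Let $k\geq1$, and assume that $\nabla^jR$ is constant for all $j<k$. Then $\nabla^kR$ vanishes when its first slot is filled with $e_b$. By the Ricci identities, it is constant when any one of its $k$ derivative slots is so filled. By (B), differentiated $k-1$ times, and the symmetries of $R$, the same is true for the four remaining slots. Consider now a term of (A). If $i,j<k$, it is constant. Otherwise its factors are $R$ and $\nabla^kR$; it is constant if $\nabla^kR$ contains an $e_a$, and zero if $R$ contains both. So $\nabla^kR$ has constant Laplacian, and the claim follows.

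Thus, for each $y\in\R^4$, parallel transport along $\Psi$ is a linear isometry from $T_{\Psi(0)}M$ to $T_{\Psi(y)}M$ which preserves $R$ and all its covariant derivatives. As $M$ is real-analytic, complete and simply-connected, this map is the differential of an isometry of $M$ \cite[Chapter VI, \S\S6--7]{KoNo}. Hence $M$ has infinitely many isometries. But, by Bochner's theorem, a compact simply-connected Ricci-flat manifold has no nonzero Killing field, so its isometry group is finite. This is a contradiction.
\end{proof}

\section{The loop space and the injectivity radius of a compact hyperk\"ahler manifold} \label{section:loops}

Putting the last two sections together, we obtain our second main result.

\begin{thm} \label{thm:connected}
Let $M$ be a compact simply-connected hyperk\"ahler manifold. Then, for every $b>0$, the set $\{\gamma\in\Lambda M\,|\,E(\gamma)<b\}$ is path-connected. Thus, for any $\eta>0$, a closed curve of length $\ell$ can be contracted to a point through closed curves of length less than $\ell+\eta$.
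\end{thm}
\begin{proof}
The constant curves lie in one component of this open set. Suppose that $\W$ is another component. The energy satisfies the Palais--Smale condition on $\Lambda M$ (see \cite{Kli-book}). So it attains its infimum on $\W$, along a compact set $\CC$ of nonconstant closed geodesics. By Remark \ref{rem:min}, these are locally minimising and stable.

By Theorem \ref{thm:cylinder}, each $c\in\CC$ generates a flat cylinder. The curves $c_s$ depend continuously on $s$ and have the same energy as $c$. Hence they lie in $\W$, and so in $\CC$. Propositions \ref{prop:flatlimit} and \ref{prop:rigid} now contradict each other.

For the last assertion, parametrise the curve with constant speed and take $b=(\ell+\eta)^2$.
\end{proof}

We denote by $\inj(M)$ the injectivity radius, by $\conj(M)$ the conjugate radius, and by $K_{\max}$ the maximum of the sectional curvature. Note that $K_{\max}>0$ if $M$ is Ricci-flat and not flat.

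\begin{cor} \label{cor:inj}
Let $M$ be a compact simply-connected hyperk\"ahler manifold; for example, a Ricci-flat K3 surface. Then
$$\inj(M)=\conj(M)\geq\frac{\pi}{\sqrt{K_{\max}}}\,.$$
In particular, every nonconstant closed geodesic has length at least $2\pi/\sqrt{K_{\max}}$.
\end{cor}
\begin{proof}
We use the lifting argument of \cite{Kli}. Put $\rho=\conj(M)$, and let $\gamma$ be a closed curve of length less than $2\rho$. Cut it into two arcs issuing from $\gamma(0)$, each of length less than $\rho$. The map $\exp_{\gamma(0)}$ is a local diffeomorphism on the open ball of radius $\rho$. So, by the Gauss lemma, both arcs lift to this ball, starting from the origin. Whether the two lifts have the same endpoint does not depend on the cut, and does not change under a homotopy through curves of length less than $2\rho$. The endpoints agree for a constant curve, and differ for a nonconstant closed geodesic.

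So, by Theorem \ref{thm:connected}, no nonconstant closed geodesic has length less than $2\rho$. By Klingenberg's lemma, $\inj(M)$ is the smaller of $\rho$ and half the least length of such a geodesic. Hence $\inj(M)=\rho$. The inequality is Rauch's comparison theorem.
\end{proof}

\section{Deep closed geodesics on Ricci-flat manifolds} \label{section:deep}

In this section we drop the hyperk\"ahler assumption, and take into account the height of the barrier which protects a minimum of length.

\begin{defn}[cf.\ \cite{NabRot}] \label{defn:deep}
Let $\eta>0$. A nonconstant closed geodesic of length $\ell$ is \emph{$\eta$-deep} if it cannot be joined to a shorter closed curve by a path in $\Lambda M$ consisting of curves of length less than $\ell+\eta$.
\end{defn}

On a flat torus, all closed geodesics are $\eta$-deep for every $\eta$. By Theorem \ref{thm:connected}, on a compact simply-connected hyperk\"ahler manifold none is. For other holonomy groups we have the following; the proof localises that of the splitting theorem \cite{CheGro}.

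\begin{thm} \label{thm:deep}
Let $M$ be a compact Ricci-flat manifold with finite fundamental group, and let $\eta>0$. Then the $\eta$-deep closed geodesics on $M$ have only finitely many lengths. Those of a given length $\ell$ fall into finitely many classes under homotopy through curves of length less than $\ell+\eta$.
\end{thm}
\begin{proof}
Closed geodesics of bounded length form a relatively compact set in the $C^1$ topology. Two which are close enough are joined by a homotopy whose curves are longer than the shorter of the two by less than $\eta$. If both are $\eta$-deep, they then have the same length. So it suffices to bound the lengths.

Suppose that $c_j$ are $\eta$-deep closed geodesics with lengths $2m_j\to\infty$. We may assume that $p_j=c_j(0)$ tends to a point $p$. Let $B$ be a strongly convex open ball about $p$, of radius $\rho\leq\eta/16$, and take $j$ so large that $p_j\in B$. Let $\gamma_j^+$ and $\gamma_j^-$ be the two halves of $c_j$, regarded as paths from $p_j$ to $q_j=c_j(1/2)$. Consider the space of $H^1$ paths from $B$ to $q_j$ of length less than $m_j+\eta/4$, and let $\W_j^\pm$ be its component which contains $\gamma_j^\pm$. For $x\in B$, put
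$$b_j^\pm(x)=\inf\bigl\{L(\gamma)\,\big|\,\gamma\in\W_j^\pm,\ \gamma(0)=x\bigr\}-m_j\,.$$
By attaching segments of $B$ to the paths, we see that $b_j^\pm(x)\leq d(x,p_j)<2\rho$ and, as $4\rho\leq\eta/4$, that $b_j^\pm$ is $1$-Lipschitz.

Take paths in $\W_j^+$ and $\W_j^-$ which start at the same point, and deform them to $\gamma_j^+$ and $\gamma_j^-$. At each stage, join their initial points by a segment of $B$. This is a homotopy from the closed curve formed by the two paths to $c_j$, through curves of length less than $2m_j+\eta/2+2\rho<2m_j+\eta$. As $c_j$ is $\eta$-deep,
$$b_j^++b_j^-\geq0\quad\text{on }B\,.$$
In particular, $b_j^\pm(p_j)=0$ and $|b_j^\pm|<2\rho$.

By the usual reduction to broken geodesics, the infimum which defines $b_j^\pm(x)$ is attained by a geodesic $\gamma\in\W_j^\pm$. Let $P_t$ be parallel transport along $\gamma$. For $y=\exp_xX$ near $x$, let $\beta(y)+m_j$ be the length of the path $t\mapsto\exp_{\gamma(t)}\bigl((1-t)P_tX\bigr)$, which belongs to $\W_j^\pm$. Then $\beta$ is smooth, $\beta\geq b_j^\pm$ and $\beta(x)=b_j^\pm(x)$. As $M$ is Ricci-flat, the second variation formula gives
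$$\Delta\beta(x)=\frac{\dim M-1}{L(\gamma)}\leq\frac{\dim M-1}{m_j-2\rho}\,.$$
So this bound holds for $\Delta b_j^\pm$ in the barrier sense, and hence in the viscosity sense.

After passing to a subsequence, the $b_j^\pm$ converge uniformly to $1$-Lipschitz superharmonic functions $b^\pm$. Their sum is nonnegative and vanishes at $p$, so it vanishes identically. Thus $b^+$ is harmonic. Along the initial arc of $\gamma_j^+$ of length $\rho/2$, the function $b_j^+$ decreases at unit rate. Hence $|\grad b^+|$ attains its upper bound $1$ in $B$. By the Bochner formula and the maximum principle, $\grad b^+$ is a nonzero parallel field on $B$.

By real-analyticity, it extends to a parallel field on the universal cover of $M$. There it is the gradient of a function without critical points. This is impossible, as the universal cover is compact.
\end{proof}

\begin{rem}
Thus, if the growth law of \cite{GaoDou} holds on some Calabi--Yau manifold with finite fundamental group, then it is due to minima whose barriers tend to zero.
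\end{rem}

\section{A construction of locally minimising closed geodesics} \label{section:example}

We end by showing that, in higher dimensions, Theorem \ref{thm:connected} cannot be improved to the statement of Corollary \ref{cor:K3}. We use a known automorphism of certain Fano varieties of lines (see \cite{Nam}).

\begin{thm} \label{thm:example}
There exist compact simply-connected eight-manifolds, with holonomy $Sp(2)$, which have locally minimising closed geodesics.
\end{thm}
\begin{proof}
Let $C_1=\{f_1(x)=0\}$ and $C_2=\{f_2(y)=0\}$ be smooth plane cubics, and let $M$ be the variety of lines on the smooth cubic fourfold $f_1(x)+f_2(y)=0$. By \cite{BeaDon}, $M$ is an irreducible holomorphic symplectic fourfold, and its $H^{2,0}$ is naturally isomorphic to the $H^{3,1}$ of the cubic. Give $M$ the Ricci-flat metric in the Pl\"ucker class \cite{Yau}; its holonomy is $Sp(2)$.

The map $(x,y)\mapsto(x,e^{2\pi{\rm i}/3}y)$ preserves the equation of the cubic and has determinant $1$, so it acts trivially on $H^{3,1}$. Hence it induces an isometry $\kappa$ of $M$, of order three, which preserves $I_1,I_2,I_3$. The fixed lines are those which join $C_1$ to $C_2$. So the fixed set is a totally geodesic hyperk\"ahler submanifold $T=C_1\times C_2$. Its metric is Ricci-flat K\"ahler, in the class of $\mathcal O(1,1)$. Therefore it is a product of flat metrics whose areas do not depend on $f_1,f_2$.

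On the normal bundle of $T$ we have $\dif\kappa=e^{2\pi J/3}$, where $J$ is a parallel complex structure which commutes with the $I_a$. The normal holonomy lies in the centraliser of $\dif\kappa$ in $Sp(1)$, which is a circle. So the normal curvature is $\omega\otimes J$, where $\omega$ is a closed anti-self-dual two-form on the flat torus $T$; in particular, $\omega$ is parallel. Any closed geodesic of $T$ generates a flat cylinder which covers $T$, so $\omega\neq0$ by Proposition \ref{prop:rigid}. Also, $\int_T|\omega|^2=-\int_T\omega\wedge\omega$ is a characteristic number, and so $|\omega|$ does not depend on $f_1,f_2$.

By letting the $j$-invariant of $C_1$ tend to infinity, we obtain closed geodesics $c$ in $T$ whose length $\ell$ is as small as we please. The normal holonomy around $c_s$ is $e^{\vartheta(s)J}$, where $\partial_a\vartheta=\pm\,\omega(\dot c,I_a\dot c)$. These derivatives are constant and not all zero. So, replacing $c$ by a suitable $c_s$, we may assume that the normal holonomy around $c$ is $-1$. Then $\|Y'\|^2\geq\pi^2\|Y\|^2$ for periodic normal fields $Y$. By \eqref{e:curv2}, $|R_{\dot c}|\leq C\ell^2|\omega|$ for an absolute constant $C$. Hence, if $\ell$ is small, $Q$ is positive definite on normal fields.

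The form $Q$ is the orthogonal sum of its normal and tangential parts. The latter is $\|Y'\|^2$, and its kernel is the tangent space of the four-dimensional manifold of translates of $c$ in $T$. Near $c$, this is therefore a nondegenerate critical manifold of $E$, of index zero. By the Morse--Bott lemma, $c$ is a local minimum point of $E$ on $\Lambda M$. By Remark \ref{rem:min}(3), it is locally minimising.
\end{proof}

\end{document}
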